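\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Flexibility of Shock-Free Potential Flows]
{Flexibility of Shock-Free Steady Potential Flows in Three Dimensions}
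\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{potential flow, transonic shock, duct, shock-free flow,
$h$-principle, compensated compactness}\subjclass[2020]{76H05, 76J20, 35M10, 35A02, 35D30}

\begin{abstract}
We prove a theorem of Nash--Kuiper type for steady potential flow in
three dimensions: on a compact set, every $C^1$ function with
supersonic gradient is a uniform limit of exact solutions with
H\"older continuous velocity. As a consequence, the Chen--Yuan
uniqueness theorem for transonic shocks in a duct fails in this
class, and continuous transonic flow past a wing, in contrast with
Morawetz's theorem, can persist under all small changes of the wing
in a part of the supersonic zone. We also construct H\"older
continuous irrotational solutions of the full steady Euler system
that are not determined by their upstream part and that form a
noncompact family. Thus the subsonic--sonic compactness theorem does
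not extend to any Mach number above one. The proof is based on
superposing many Mach waves with random phases and on deforming the
density--speed relation.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

Several basic results on steady transonic flow are rigidity theorems.
Chen and Yuan \cite{CY} proved that a uniform supersonic stream in a
straight duct can pass through a transonic shock for only one value
of the uniform exit pressure, and that the shock is then flat and
separates two uniform states; see \cite{LY,FLY,HLY} for other nozzles
and for the plane Euler system. Morawetz \cite{M1} proved that a
smooth transonic flow past a plane profile is in general destroyed by
a small change of the profile in the supersonic zone. Families of
flows are also known to be compact, in the subsonic--sonic range in
every dimension \cite{CDSW,HWW,CHW} and, under suitable bounds, in
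the transonic range in the plane \cite{M2,CSW}. One would like to
know how large the class of flows can be for such statements to hold.
The physical entropy condition concerns only shocks, so the first
class to consider consists of flows whose velocity is continuous away
from admissible shocks. In this paper, we show that in three
dimensions all three kinds of rigidity fail in this class.

The steady potential flow equation is (cf. \cite{Bers})
\begin{equation}\label{pf}
\dv\big(\rho(|\nabla\vp|)\nabla\vp\big)=0,
\end{equation}
where, for a polytropic gas with pressure $p=\rho^\gamma/\gamma$ and
Bernoulli constant $b_0$,
\begin{equation}\label{law}
\rho(q)=\big(1+(\gamma-1)(b_0-\tfrac12q^2)\big)^{\frac1{\gamma-1}}
\ \ \text{if }\gamma>1,\qquad
\rho(q)=e^{b_0-\frac12q^2}\ \ \text{if }\gamma=1.
\end{equation}
The density is positive for speeds $q$ below a limit $q_m$, which is
infinite if $\gamma=1$. The Mach number $M$, given by
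$M^2=-q\rho'/\rho$, increases with $q$ and equals $1$ at the critical
speed $c_*$. A velocity $u$ is supersonic if $c_*<|u|<q_m$. We write
$j(u)=\rho(|u|)u$ for the mass flux and fix $\alpha=1/2000$.

\begin{definition}
A \emph{shock-free flow} is a distributional solution of \eqref{pf}
whose velocity $\nabla\vp$ is of class $C^{\alpha}$ up to the
boundary. A \emph{short pair} in an open set $O\subset\R^3$ is a pair
$(\bar\vp,\bar\rho)$ such that $\nabla\bar\vp$ and $\log\bar\rho$ are
bounded and Lipschitz on $\overline O$, the speed $|\nabla\bar\vp|$
ranges in a compact subset of $(c_*,q_m)$, and
$$
\bar\rho\le\rho(|\nabla\bar\vp|)\ \ \text{in }O,\qquad
\bar\rho=\rho(|\nabla\bar\vp|)\ \ \text{on }\p O.
$$
\end{definition}

Short pairs take the place of the short immersions of Nash
\cite{Nash} and Kuiper \cite{Kuiper}. Our main theorem has no
smallness assumption.

\begin{theorem}\label{T1}
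{\rm(i)} Let $(\bar\vp,\bar\rho)$ be a short pair in $O$, and let
$\ve>0$. There are a function $\psi$ and a vector field $W$ in
$C^{1,\alpha}(\R^3)$, vanishing with their gradients outside $O$,
such that $|\psi|+|W|<\ve$, the gradient of $\vp=\bar\vp+\psi$ is
supersonic, and
$$
j(\nabla\vp)=\bar\rho\nabla\bar\vp+\curl W\qquad\text{in }O.
$$
In particular, $\vp$ is a shock-free flow if
$\dv(\bar\rho\nabla\bar\vp)=0$.

{\rm(ii)} Every $C^1$ function with supersonic gradient near a
compact set in $\R^3$ is, on that set, a uniform limit of supersonic
shock-free flows defined near it.
\end{theorem}

Conversely, a $C^1$ function that is a uniform limit of $C^1$
functions with supersonic gradients satisfies
$c_*\le|\nabla\vp|\le q_m$ in the interior. So, apart from the range
of the speed, equation \eqref{pf} puts no constraint on such limits.

\medskip
Next, consider the duct $D=(-1,1)\times\Omega$. Given
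$u^-\in(c_*,q_m)$ and $c_1\in(0,c_*)$, the problem of \cite{CY} is to
solve \eqref{pf} in $D$ with
\begin{equation}\label{bc}
\begin{aligned}
&\vp=-u^-,\quad \p_1\vp=u^- &&\text{on }\{-1\}\times\Omega,\\
&|\nabla\vp|=c_1,\quad \p_1\vp\ge0 &&\text{on }\{1\}\times\Omega,\\
&\nabla\vp\cdot n=0 &&\text{on }(-1,1)\times\p\Omega.
\end{aligned}
\end{equation}
A \emph{transonic shock solution} is a Lipschitz function that solves
\eqref{pf} on both sides of a $C^1$ graph $x_1=f(x_2,x_3)$, is
supersonic upstream and subsonic downstream, and satisfies \eqref{bc}
pointwise. Across the graph, the normal mass flux is continuous and
the density increases. Let $u^+<c_*$ be defined by
$\rho(u^+)u^+=\rho(u^-)u^-$. The theorem of Chen and Yuan states
that, among functions that are $C^2$ on both sides of the front, a
solution exists only if $c_1=u^+$, and it is then a flat shock
between the states $u^\pm e_1$.

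\begin{theorem}\label{T2}
Let the flow upstream of the front be any supersonic shock-free flow,
and let $t\in(-1,1)$.

{\rm(i)} If $\Omega$ is a bounded $C^3$ domain and $c_1=u^+$, there
is a continuum of transonic shock solutions with front $\{x_1=t\}$.

{\rm(ii)} If $\Omega=(0,\pi)^2$, there is a transonic shock solution
with front $\{x_1=t\}$ for every $c_1$ in an interval
$[u^+,u^++\ve)$.

These solutions are smooth near the entry, on both sides of the
front, and in the subsonic region.
\end{theorem}

\medskip
We now turn to flow past a wing. Let $\phi(x_1,x_2)$ be a smooth
plane solution of \eqref{pf} with the slip condition on a smooth
wall, for example a transonic flow past a profile. Suppose that it is
supersonic at a wall point. We take this point as the origin and
choose the axes so that, near it, the fluid occupies $x_2>w(x_1)$,
with $w(0)=w'(0)=0$ and $\p_1\phi(0)>0$. We regard $\phi$ as a flow
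past a wing that spans a tunnel with side walls $x_3=0,\pi$.

\begin{theorem}\label{T3}
Let $B\subset\R^2$ be a neighborhood of the origin. There are an
interval $I$ around $0$ and, for small $s>0$, profiles $w_s$ with the
following properties. They differ from $w$ only inside $B$ and tend
to $w$ in $C^\infty$ as $s\to0$. For each $s$ there is $\ve_s>0$ such
that, for \emph{every} smooth function $b(x_1,x_3)$ that is supported
in $I\times\R$, is even and $2\pi$-periodic in $x_3$, and satisfies
$\|b\|_{C^3}<\ve_s$, the wing
$$
x_2=w_s(x_1)+b(x_1,x_3)
$$
carries a shock-free flow. This flow satisfies the slip condition
pointwise and coincides with $\phi$ outside $B\times(0,\pi)$.
\end{theorem}

The perturbation $b$ may be independent of $x_3$, as in Morawetz's
setting. The flow is then still three-dimensional.

\medskip
The flows above have no inadmissible shocks, but they need not
conserve momentum in the sense of distributions. One could therefore
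hope to restore rigidity by imposing
\begin{equation}\label{mom}
\dv\big(\rho\nabla\vp\otimes\nabla\vp+pI\big)=0.
\end{equation}
Since the entropy and the Bernoulli function are constant, a solution
of \eqref{pf} and \eqref{mom} is an irrotational weak solution of the
full steady Euler system with no entropy production. The last theorem
shows that even this gives neither uniqueness nor compactness.

\begin{theorem}\label{T4}
Let $q\in(c_*,q_m)$ and $\ve>0$. Let $\mathcal S$ be the set of
shock-free flows in the duct $\R\times(0,\pi)^2$ that satisfy
\eqref{mom}, the slip condition, and $|\nabla\vp-qe_1|<\ve$.

{\rm(i)} There are two distinct flows in $\mathcal S$ that coincide
for $x_1\le0$.

{\rm(ii)} There is a sequence $\vp_k\in\mathcal S$ such that
$\nabla\vp_k\rightharpoonup\bar u$ and
$j(\nabla\vp_k)\rightharpoonup\bar m$ weakly-$*$ in $L^\infty$, with
$\bar m\ne j(\bar u)$ almost everywhere. In particular, no
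subsequence of $\nabla\vp_k$ converges almost everywhere on any open
set.
\end{theorem}

Hence the bound $M\le1$ in the compactness theorems of \cite{HWW,CHW}
cannot be replaced by $M\le1+\ve$. In three dimensions, compactness
of transonic flows cannot follow from uniform bounds and the balance
laws of mass, momentum, energy and entropy.

\begin{remark}
Convex integration has produced many solutions of the Euler equations
\cite{DS1,CDK}, including continuous ones \cite{GK} and steady ones
\cite{CS,Huang}. Those constructions use vortical oscillations, and
Elling \cite{Elling} suggested that vorticity is the cause of the
non-uniqueness. For a non-monotone flux, Lipschitz solutions are
obtained by lamination, as in \cite{KY}; for \eqref{pf} a laminate
consists of compression and expansion shocks. The closest earlier
work that we know is by Chen, Vasseur and Yu \cite{CVY}. They
construct continuous solutions of certain one-dimensional $2\times2$
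systems, using second-order correctors and a structural condition
that makes the resonant self-interaction of a wave small. We have no
such condition, and obtain the smallness from the circle of Mach
directions available in three dimensions. We borrow the partition of
unity in velocity space from \cite{DS2}, the mollified iteration from
\cite{CDS}, the cut-off at levels of the defect from \cite{CaS}, and
the random signs from Salem and Zygmund \cite{SZ}.
\end{remark}

\begin{remark}
We have not tried to optimize $\alpha$. We do not claim that these
flows are vanishing viscosity limits. Theorem \ref{T3} concerns wings
near one that carries a smooth flow, and does not settle the
existence of transonic flow past a general body.
\end{remark}

Section 2 contains the basic construction. Theorems
\ref{T1}--\ref{T4} are proved in Sections 3--6.

\section{Superposition of Mach Waves}

In this section, $\rho(q)$ is any smooth positive function on an open
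interval such that $M^2:=-q\rho'/\rho>1$. We put $c=q/M$ and define
$p$ by $p'=-q\rho$. Let $S(u)=u\otimes j(u)+pI$, and let $J(u)$ be
the $4\times3$ matrix with first row $j(u)$ and remaining rows
$S(u)$. Divergence, curl and cross products act on rows. A
superscript $0$ denotes the first row, and a superscript $S$ the
other three. We have $Dp=-j$ and
$$
g(a,b):=a\cdot Dj(u)b=\rho\big(a\cdot b-c^{-2}(u\cdot a)(u\cdot b)\big).
$$
The normals of the Mach waves at $u$ form the circle
$$
\cC(u)=\{\omega\in\mathbb S^2:\ u\cdot\omega=c\},
$$
on which $g(\omega,\omega)=0$. Let $\cP$ be the space of polynomials
of degree at most two on $\mathbb S^2$. Put
$R(u,\omega)=\frac12D^2J(u)(\omega,\omega)$. For $\mu\in\cP$, let
$A(u)\mu$ be the mean of $\mu(\omega)R(u,\omega)$ over $\cC(u)$. This
is the mean flux of waves with angular intensity $\mu$.

\begin{lemma}\label{L1}
Let $\omega,\omega'\in\cC(u)$ be distinct, and let
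$n=\omega\pm\omega'$.

{\rm(a)} We have $(DJ(u)\omega)\omega=0$ and
$g(n,n)=\mp\rho|\omega-\omega'|^2$. Moreover, $Hn=0$ for
\begin{equation}\label{H}
H=\eta\,DJ(u)n+\tfrac14D^2J(u)(\omega,\omega'),\qquad
\eta=-\frac{n\cdot D^2j(u)(\omega,\omega')}{4g(n,n)}.
\end{equation}

{\rm(b)} The rows of $R(u,\omega)$ are
\begin{equation}\label{R}
R^0=-\frac\rho c\,\omega+\frac{\rho c'}{qc}\,u,\qquad
R^S=u\otimes R^0+\rho\,\omega\otimes\Big(\omega-\frac uc\Big).
\end{equation}
For $e\in\R$ and $b\perp u$, with $\Gamma=M'/(qM)$,
\begin{equation}\label{A0}
A^0(u)(e+b\cdot\omega)=-e\,\Gamma j(u)-\frac{\rho}{2c}(1-M^{-2})\,b.
\end{equation}
\end{lemma}

\begin{proof}
For all vectors $a,b$,
\begin{align*}
DS\,a&=u\otimes Dj\,a+a\otimes j-(j\cdot a)I,\\
D^2S(a,b)&=u\otimes D^2j(a,b)+a\otimes Dj\,b+b\otimes Dj\,a-g(a,b)I.
\end{align*}
Hence $(DS\,a)a=g(a,a)u$. Since
$g(\omega,\omega)=g(\omega',\omega')=0$, we also have
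$$
D^2S(\omega,\omega')n=\big(n\cdot D^2j(\omega,\omega')\big)u.
$$
Thus the last three components of $Hn$ are $u$ times the first, which
vanishes by the choice of $\eta$. Also
$g(\omega,\omega')=-\frac\rho2|\omega-\omega'|^2$. This proves (a).

For (b), expand $j(u+s\omega)$ to second order, using
$|u+s\omega|^2=q^2+2cs+s^2$ and $\rho'=-q\rho/c^2$, and use the
formula for $D^2S$. The means of $\omega$ and $(b\cdot\omega)\omega$
over $\cC(u)$ are $cu/q^2$ and $\frac12(1-M^{-2})b$. This gives
\eqref{A0}.
\end{proof}

Let $\cG$ be the group generated by the maps $x_i\mapsto-x_i$ and
$x_i\mapsto x_i+2\pi$, $i=2,3$. It acts in the usual way on
functions, vector fields and tensors, and on the variable $\omega$
through its linear part. If a continuous velocity field is invariant
under both maps for a given $i$, it satisfies the slip condition on
the planes $x_i=0,\pi$.

\begin{lemma}\label{L2}
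Let $K$ be a compact interval of speeds, let $\delta>0$ be
sufficiently small, and let $\Lambda\ge1$. Put
$\ell=\delta^4/\Lambda$ and $\lambda=\Lambda\delta^{-6}$. Let
$O\subset\R^3$ be open. Suppose that $u:O\to\R^3$ and $\mu:O\to\cP$
satisfy
$$
|u|\in K,\qquad 0\le\mu\le16\delta^2,\qquad
|\nabla u|\le\Lambda,\qquad |\nabla_x\sqrt\mu|\le\Lambda,
$$
and that $\mu=0$ within distance $3\ell$ of $\p O$. Then there are a
smooth function $\psi$ and a smooth $4\times3$ matrix field $W$,
supported within distance $\ell$ of $\supp\mu$, such that
\begin{gather}
|\nabla^i\psi|+|\nabla^iW|\le\delta^{0.9}\lambda^{i-1},\qquad 0\le i\le3,
\label{e1}\\
\big|J(u+\nabla\psi)-J(u)-A(u)\mu-\curl W\big|\le\delta^{2.05}.\label{e2}
\end{gather}
For fixed $\delta$ and $\Lambda$, the values of $\psi$ and $W$ near
$x$ depend only on $u$ and $\mu$ in $B_{2\ell}(x)$. Every symmetry of
$(O,u,\mu)$ in $\cG$ is inherited by $\psi$ and $\curl W$. The
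smallness of $\delta$ depends only on $K$ and $\rho$, and is uniform
for $\rho$ in a smooth family with compact parameter set.
\end{lemma}

\begin{proof}
Constants depend only on $K$ and $\rho$. Put
$N=\lceil\delta^{-2}\rceil$, and let $L$ be the least odd integer
with $L\ge\delta^{-1/8}$.

\smallskip
{\it Step 1. Directions.} Consider the points
$\nu\in N^{-1}(\Z+\frac12)^3$ within distance $2/N$ of
$\{v:|v|\in K\}$. Call $\nu$ and $\nu'$ neighbors if
$|\nu-\nu'|_\infty=1/N$. The linear parts of the elements of $\cG$
form a group of order four, which acts freely on these points. We
inscribe a regular $L$-gon in each circle $\cC(\nu)$, equivariantly,
so that vertices belonging to neighbors are at least $c_0/L$ apart.

To do so, treat one orbit at a time. The polygon in $\cC(\nu)$ is
determined by an angle modulo $2\pi/L$. A polygon in a neighboring
circle lies within $O(\delta^2)$ of a regular $L$-gon in $\cC(\nu)$,
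and $\delta^2\ll1/L$. So each neighbor already treated excludes a set
of angles of measure $O(c_0/L)$. The same is true of a neighbor that
is a mirror image of $\nu$, because its polygon turns in the opposite
sense. If a neighbor is the image of $\nu$ under the half-turn, then
$\nu$ is $O(\delta^2)$-close to the $x_1$-axis, and no angle is
excluded because $L$ is odd. There are at most $26$ neighbors, so a
small constant $c_0$ works.

We label all vertices by an index $a$. The vertex $\omega_a$ lies on
$\cC(\nu_a)$. Choose $k_a\in N^{-1}\Z^3$ with
$|k_a-\omega_a|\le\delta^2$, again equivariantly.

\smallskip
{\it Step 2. Phases.} There are signs $\epsilon_a=\pm1$ such that,
for every $\nu$ and every monomial $P$ of degree at most four,
\begin{equation}\label{SZ}
\sup_{y\in\R^3}\Big|\sum_{\nu_a=\nu}\epsilon_aP(\omega_a)\cos(2k_a\cdot y)\Big|
\le C(L\log N)^{1/2}.
\end{equation}
Indeed, the sum is $2\pi N$-periodic and its gradient is at most
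$4L$. It therefore suffices to bound it on a net of $O((NL)^3)$
points. For independent random signs, Hoeffding's inequality bounds
the probability that it exceeds $t$ at a given point by
$2e^{-t^2/(2L)}$. A union bound gives \eqref{SZ}. We choose the signs
for one $\nu$ in each orbit and copy them to the others.

Let $\lambda'$ be the least multiple of $N$ with
$\lambda'\ge\lambda$. Put $\theta_a=\lambda'k_a\cdot x$ if
$\epsilon_a=1$, and $\theta_a=\lambda'k_a\cdot x+\pi/2$ otherwise.
Then $\cos2\theta_a=\epsilon_a\cos(2\lambda'k_a\cdot x)$.

\smallskip
{\it Step 3. Amplitudes.} Take
$\vartheta\in C_c^\infty((-\frac34,\frac34)^3)$, even in each
variable, with $\sum_{z\in\Z^3}\vartheta(\cdot-z)^2=1$. Put
$$
\vartheta_\nu=\vartheta(N(u-\nu)),\qquad
\tilde h_a=(2/L)^{1/2}\,\vartheta_{\nu_a}\sqrt{\mu(\cdot,\omega_a)}.
$$
Extend $\tilde h_a$ by zero, and let $h_a$ be its convolution with a
radial mollifier supported in $B_\ell$. As
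$|\nabla\tilde h_a|\le C\Lambda/\delta$,
\begin{equation}\label{amp}
|h_a-\tilde h_a|\le C\delta^3,\qquad
|\nabla^ih_a|\le CL^{-1/2}\delta\,\ell^{-i}.
\end{equation}
On $\supp h_a$ we have $|u-\nu_a|_\infty<1/N$. So at most eight
points $\nu$ contribute at a given $x$, and they are mutual
neighbors.

\smallskip
{\it Step 4. The perturbation.} We define two kinds of modes $r$. For
a single mode $r=a$, we have $h_r,\theta_r,k_r$ already, and put
$$
n_r=\omega_a,\qquad\eta_r=1,\qquad H_r=DJ(\nu_a)\omega_a.
$$
A pair mode is $r=(a,a',\pm)$, where $(a,a')$ is an ordered pair of
distinct indices with $\nu_a,\nu_{a'}$ equal or neighbors. For it we
put
$$
h_r=h_ah_{a'},\qquad\theta_r=\theta_a\pm\theta_{a'},\qquad
k_r=k_a\pm k_{a'}.
$$
Let $\omega'$ be the point of $\cC(\nu_a)$ nearest to $\omega_{a'}$,
put $n_r=\omega_a\pm\omega'$, and define $H_r,\eta_r$ by \eqref{H} at
$u=\nu_a$, $\omega=\omega_a$.

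In all cases, $H_rn_r=0$ and $|k_r-n_r|\le C\delta^2$. For pair
modes, Step 1 gives
$$
|\eta_r|+|H_r|\le CL^2,\qquad |k_r|\ge(CL)^{-1}.
$$
By \eqref{amp}, the sum $\sum_r|\nabla^ih_r|$ is at most
$CL^{1/2}\delta\ell^{-i}$ over single modes and at most
$CL\delta^2\ell^{-i}$ over pair modes. Set
$$
\psi=\frac1{\lambda'}\sum_r\eta_rh_r\sin\theta_r,\qquad
W=\frac1{\lambda'}\sum_rh_r\frac{H_r\times k_r}{|k_r|^2}\sin\theta_r .
$$
Since $\lambda\ell=\delta^{-2}$ and
$L^{1/2}\delta+L^4\delta^2\le C\delta^{15/16}$, estimate \eqref{e1}
holds. The statements on support, locality and symmetry follow from
the definition.

\smallskip
{\it Step 5. The error.} Write $\approx$ for equality up to
$O(L^4\delta^3)=O(\delta^{2.5})$. A derivative that falls on $h_r$
gains the factor $(\lambda\ell)^{-1}=\delta^2$. Also
$k\times(H\times k)=|k|^2H-(Hk)\otimes k$ and
$|H_rk_r|\le C|H_r|\delta^2$. Therefore
$$
\curl W\approx\sum_rh_rH_r\cos\theta_r,\qquad\nabla\psi\approx w_1+w_2,
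$$
where $w_1$ and $w_2$ are the sums of $\eta_rh_rn_r\cos\theta_r$ over
single and pair modes. We have $|w_1|\le CL^{1/2}\delta$ and
$|w_2|\le CL^3\delta^2$. By Taylor's formula,
$$
J(u+\nabla\psi)-J(u)\approx DJ(u)(w_1+w_2)+\tfrac12D^2J(u)(w_1,w_1).
$$
In each term, replace $u$ by $\nu_a$ and $\omega_{a'}$ by $\omega'$.
Using
$2\cos\theta_a\cos\theta_{a'}=\sum_\pm\cos(\theta_a\pm\theta_{a'})$
and \eqref{amp}, we obtain
\begin{align*}
J(u+\nabla\psi)-J(u)-\curl W
&\approx\sum_ah_a^2R(\nu_a,\omega_a)\cos^2\theta_a\\
&\approx\sum_\nu\frac{\vartheta_\nu^2}{L}\sum_{\nu_a=\nu}
\mu(\cdot,\omega_a)R(\nu,\omega_a)(1+\cos2\theta_a).
\end{align*}
Here $\mu R$ is a polynomial of degree at most four in $\omega$, with
coefficients $O(\delta^2)$. Its mean over a regular $L$-gon equals
its mean over the circle. So the terms without $\cos2\theta_a$ add up
to $\sum_\nu\vartheta_\nu^2A(\nu)\mu\approx A(u)\mu$. By \eqref{SZ},
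the other terms are at most $C\delta^2(L^{-1}\log N)^{1/2}$. Since
$1/16>0.05$, this proves \eqref{e2}.
\end{proof}

\section{Proof of Theorem \ref{T1}}

We return to the gas \eqref{law}, for which $\Gamma>0$. The proof has
four steps.

\medskip
{\it Step 1. Small defects.} We first prove a perturbative statement,
in which the flux need not be exactly parallel to the velocity.

\begin{lemma}\label{L3}
For each compact interval $K\subset(c_*,q_m)$ there is $\ve_0>0$ with
the following property. Let $\bar u=\nabla\bar\vp$ and $\bar m$ be
bounded Lipschitz vector fields on $\overline O$, with
$|\bar u|\in K$. Suppose that the defect $r=\bar m-j(\bar u)$
vanishes on $\p O$ and satisfies
\begin{equation}\label{cone}
|r|\le\ve_0,\qquad\Big|r+|r|\frac{\bar u}{|\bar u|}\Big|\le\ve_0|r|.
\end{equation}
Then there are $\psi,W\in C^{1,\alpha}(\R^3)$, vanishing with their
gradients outside $O$ and as small as we please in $L^\infty$, such
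that $\bar u+\nabla\psi$ is supersonic and
$$
j(\bar u+\nabla\psi)=\bar m+\curl W.
$$
Every symmetry of $(O,\bar u,\bar m)$ in $\cG$ is inherited by
$\psi$.
\end{lemma}

\begin{proof}
Let $K'\subset(c_*,q_m)$ be a compact interval with $K$ in its
interior. For a small $\delta_0=\delta_0(K')$ and a large
$\Lambda_0\ge1$, put
\begin{equation}\label{par}
\delta_{n+1}=\delta_n^{1.01},\qquad\Lambda_{n+1}=\Lambda_n\delta_n^{-9},
\qquad\text{so that}\quad\Lambda_{n+1}\le\Lambda_0\delta_n^{-909}.
\end{equation}
By \eqref{A0}, $A^0(u)$ is an isomorphism from
$\{e+b\cdot\omega:b\perp u\}$ onto $\R^3$. Denote its inverse by
$B(u)$. We construct pairs $(u_n,m_n)$, starting with
$(\bar u,\bar m)$, and write $\mu_n=B(u_n)(m_n-j(u_n))$. If $\ve_0$
is small, then $\mu_0=e+b\cdot\omega$, where $e$ is Lipschitz,
vanishes on $\p O$, and satisfies
$$
0\le e\le\delta_0^2,\qquad\tfrac34e\le\mu_0\le\tfrac54e.
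$$
Take $\Lambda_0\ge|\nabla e|+|\nabla u_0|+|\nabla m_0|$, and let
$O_n=\{e>\delta_n^2\}$. The inductive assumptions are:
\begin{equation}\label{ind}
\begin{gathered}
(u_n,m_n)=(u_0,m_0)\ \ \text{outside }O_n,\qquad
\tfrac12\delta_n^2\le\mu_n\le16\delta_n^2\ \ \text{in }O_n,\\
|u_n-u_0|\le\sum_{i<n}\delta_i^{0.9},\qquad
|\nabla u_n|+|\nabla m_n|\le\Lambda_n.
\end{gathered}
\end{equation}
They hold for $n=0$, as $O_0$ is empty, and they imply $|u_n|\in K'$.

Let $\chi=\chi_0(e/\delta_{n+1}^2)$, where $\chi_0$ is a fixed smooth
function with values in $[0,1]$ that equals $0$ on $[0,4]$ and $1$ on
$[8,\infty)$. Put $\mu=\chi^2(\mu_n-\delta_{n+1}^2)$. On $\supp\chi$
we have $\mu_n\ge3\delta_{n+1}^2$. Hence $0\le\mu\le16\delta_n^2$ and
$|\nabla\sqrt\mu|\le\Lambda_n\delta_n^{-3}$. We apply Lemma \ref{L2}
with $\delta=\delta_n$ and $\Lambda=\Lambda_n\delta_n^{-3}$, so that
$\lambda=\Lambda_{n+1}$. The $3\ell$-neighborhood of $\supp\chi$ lies
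in $O_{n+1}$, since $\ell\Lambda_0\le\delta_n^4$. Call the result
$\psi_n,W_n$, and put
$$
u_{n+1}=u_n+\nabla\psi_n,\qquad m_{n+1}=m_n+\curl W_n^0.
$$
By \eqref{e2},
$m_{n+1}-j(u_{n+1})=A^0(u_n)(\mu_n-\mu)+O(\delta_n^{2.05})$. Since
$B(u_{n+1})=B(u_n)+O(\delta_n^{0.9})$, it follows that
$$
\mu_{n+1}=(1-\chi^2)\mu_n+\chi^2\delta_{n+1}^2+O(\delta_n^{2.05}).
$$
Where $\chi<1$, we have $e<8\delta_{n+1}^2\le\delta_n^2$ and
$\mu_n=\mu_0$. So in $O_{n+1}$ the sum of the first two terms lies
between $\frac34\delta_{n+1}^2$ and $10\delta_{n+1}^2$, while the
last term is much smaller than $\delta_{n+1}^2=\delta_n^{2.02}$.
Together with \eqref{e1}, this gives \eqref{ind} for $n+1$.

By interpolation, the $C^{1,\alpha}$ norms of $\psi_n$ and $W_n$ are
at most $C\Lambda_0^\alpha\delta_n^{0.9-909\alpha}$, which is
summable. Thus $\psi=\sum\psi_n$ and $W=\sum W_n^0$ converge in
$C^{1,\alpha}$, and their supremum norms are at most $C/\Lambda_0$.
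By \eqref{ind}, $m_n-j(u_n)\to0$ uniformly. All steps preserve the
symmetries.
\end{proof}

{\it Step 2. A family of auxiliary gases.} A large defect has to be
removed in many small steps, and the speed could then drift to $c_*$
or $q_m$. We prevent this by deforming the density law inside a
compact range of speeds.

Let $(\bar\vp,\bar\rho)$ be a short pair. Put $\bar u=\nabla\bar\vp$
and $d=\log(\rho(|\bar u|)/\bar\rho)\ge0$. We claim that there is
$f\in C_c^\infty((c_*,q_m))$, $f\ge0$, such that
$f(|\bar u|)\ge1+\sup d$ and the densities $e^{-tf}\rho$,
$0\le t\le1$, have Mach numbers $M_t$ with $M_t>1$ and $M_t'>0$ on
$(c_*,q_m)$.

Use the variable $y=\log q$, and let $P(y)=\log\rho$. Then
$P'=-M^2$ and $P''<0$. Fix $y_1>\log c_*$ below the range of
$\log|\bar u|$. Let $l$ be the affine function that agrees with $P$
at $y_1$ and at $y_2>y_1$. As $y_2\to\log q_m$, the slope of $l$
tends to $-\infty$, by \eqref{law}. So $P-l$ is as large as we please
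on the range of $\log|\bar u|$. The function $\frac12(P-l)_+$ is
supported in $[y_1,y_2]$, and its distributional second derivative is
at least $\frac12P''$. Let $f$ be its mollification at a sufficiently
small scale. Then $f_{yy}>P''$. Hence $M_t^2=-(P-tf)_y$ has a
positive derivative. It equals $M^2$ near $c_*$, so it exceeds $1$.
This proves the claim.

\medskip
{\it Step 3. Reduction to a small defect.} Let $K\subset(c_*,q_m)$ be
a compact interval with $\supp f$ in its interior, and let $\ve_0$ be
given by Lemma \ref{L3}. Fix $d_1>0$ with
$d_1\max_Kq\rho(q)\le\ve_0/2$. Put
$$
j_t(u)=e^{-d_1-tf(|u|)}j(u),\qquad
\tau=\frac{d-d_1}{f(|\bar u|)}\le1,\qquad O'=\{\tau>0\}.
$$
Then $\bar\rho\bar u=j_\tau(\bar u)$. Let $\Gamma_t>0$ be the
function $\Gamma$ of the gas $j_t$. For a large integer $k$, set
$$
t_i=1-\frac ik,\qquad\tau_i=\min(\tau,t_i),\qquad
\delta^2=\frac1k\max_{0\le t\le1}\max_K\frac f{\Gamma_t}.
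$$
We construct Lipschitz pairs $(u_i,m_i)$, $0\le i\le k$, which equal
$(u_0,m_0)=(\bar u,\bar\rho\bar u)$ outside $O'$ and satisfy
\begin{equation}\label{acc}
|u_i|\in K,\qquad|m_i-j_{\tau_i}(u_i)|\le Ci\,\delta^{2.05},
\end{equation}
with $C$ independent of $i$ and $k$.

Given $(u_i,m_i)$, write $t=t_{i+1}$ and put
$$
\mu^*=(\tau_i-\tau_{i+1})\frac{f(|u_i|)}{\Gamma_t(|u_i|)}\in[0,\delta^2],
\qquad\mu=\big(\sqrt{\mu^*}-\delta^2\big)_+^2.
$$
These intensities do not depend on $\omega$. The function $\sqrt\mu$
is Lipschitz, $|\mu-\mu^*|\le2\delta^3$, and $\supp\mu$ has positive
distance from the complement of $Z=\{\mu^*>0\}\subset O'$. Apply
Lemma \ref{L2} to the gas $j_t$, with $\Lambda$ so large that $\psi$
and $W$ are supported in $Z$ and $|\psi|+|W|<\ve/(2k)$. Put
$u_{i+1}=u_i+\nabla\psi$ and $m_{i+1}=m_i+\curl W^0$.

Outside $Z$, nothing changes, and
$j_{\tau_{i+1}}(u_i)=j_{\tau_i}(u_i)$. In $Z$, we have
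$|u_i|\in\supp f$, so $|u_{i+1}|\in K$ by \eqref{e1}. There we also
have $\tau_{i+1}=t$ and
$j_{\tau_i}(u_i)=e^{-\Gamma_t\mu^*}j_t(u_i)$. By \eqref{e2} and
\eqref{A0},
$$
j_t(u_{i+1})-\curl W^0=(1-\Gamma_t\mu)j_t(u_i)+O(\delta^{2.05})
=j_{\tau_i}(u_i)+O(\delta^{2.05}).
$$
This proves \eqref{acc} for $i+1$.

Since $k\delta^2$ is constant, after $k$ steps we have
$$
m_k=e^{-d_1}j(u_k)+O(\delta^{0.05})\ \ \text{in }O',\qquad
m_k=e^{-d}j(u_k),\ \ 0\le d\le d_1,\ \ \text{in }\overline O\setminus O'.
$$
For large $k$, the pair $(u_k,m_k)$ satisfies \eqref{cone}, and its
defect vanishes on $\p O$. Lemma \ref{L3} now gives (i).

\medskip
{\it Step 4. Proof of} (ii). After mollifying, we may assume that the
given function $\bar\vp$ is smooth, with supersonic gradient, near
the closure of a bounded neighborhood $O$ of the compact set. Since
$\bar\vp$ increases at a rate at least $c_*^2$ along the integral
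curves of $\nabla\bar\vp$, each curve leaves $\overline O$. Hence the
equation $\nabla\bar\vp\cdot\nabla v=h$ has a smooth solution on
$\overline O$ for every smooth $h$. Indeed, if $h$ is supported near
a point, integrate along a thin flow tube and cut off where the tube
has left $\overline O$; then use a partition of unity.

Take $h=-\Delta\bar\vp$, so that $\dv(e^v\nabla\bar\vp)=0$. Let
$\zeta\in C_c^\infty(O;[0,1])$ equal $1$ near the compact set. For a
small constant $s>0$, the density
$\bar\rho=s\zeta e^v+(1-\zeta)\rho(|\nabla\bar\vp|)$ forms a short
pair with $\bar\vp$. Part (i) gives functions uniformly close to
$\bar\vp$ that solve \eqref{pf} where $\zeta=1$. This completes the
proof.

\section{Proof of Theorem \ref{T2}}

Put $m_*=\rho(u^-)u^-$ and $\beta(q)=(M(q)^2-1)^{1/2}$. Let
$h_0\ge0$ be a smooth function of $x_1$ that is positive exactly on
an interval $(a_0,a_1)$ with $-1<a_0<a_1<t$, and is convex near $a_0$
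and $a_1$. Then $h_0''\ge-C_0h_0$ and $h_0'^2\le Ch_0$. For small
$\kappa>0$, let $h=\kappa h_0$, and let $v(x_1)\le u^-$ be the
supersonic speed with $\rho(v)v=m_*+h$. Put
$$
V(x_1)=-u^-+\int_{-1}^{x_1}v.
$$
We write $\nabla'$ and $\Delta'$ for derivatives in $(x_2,x_3)$.

\medskip
{\it Step 1. Proof of} (i). The pair $(Ve_0,m_*e_1)$, where $e_0=1$,
has defect $-he_1$. We modify it so that the defect vanishes on the
wall. Let $Z(s)=\frac12s^2e^{-s}\chi(s/s_0)$, where $\chi\ge0$ is a
cut-off equal to $1$ near $0$ and $s_0$ is large. For $s\ge0$,
$$
1-Z''\ge c_0\min(s,1),\qquad Z+|Z'|\le C\min(s,1),\qquad Z'^2\le CZ.
$$
Put $\zeta=\sigma^2Z(\dist(\cdot,\p\Omega)/\sigma)$. If $\sigma$ is
fixed small enough, then $\zeta\in C^3(\overline\Omega)$,
\begin{equation}\label{zeta}
1-\Delta'\zeta\ge\big(1+2C_0\beta(u^-)^2\big)\zeta,\qquad
|\nabla'\zeta|^2\le C\zeta,
\end{equation}
and $\zeta=0$, $\Delta'\zeta=1$ on $\p\Omega$. In
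$O=(-1,t)\times\Omega$, define
$$
\bar\vp=V-\frac{h'}{\rho(v)}\,\zeta,\qquad
\bar m=\big(m_*+h\Delta'\zeta,\,-h'\nabla'\zeta\big).
$$
Then $\dv\bar m=0$, and $\nabla\bar\vp=ve_1$ on the wall. Since
$Dj(ve_1)=\rho(v)\,\mathrm{diag}(-\beta(v)^2,1,1)$, Taylor's formula
gives
$$
\bar m-j(\nabla\bar\vp)=-Ee_1+O\big((h'^2+h''^2)\zeta\big),\qquad
E=h(1-\Delta'\zeta)+\beta(v)^2h''\zeta.
$$
By \eqref{zeta} and $|h''|\le h''+2C_0h$, we have
$E\ge(h+\beta(v)^2|h''|)\zeta$. So the error term is $O(\kappa E)$.
Moreover, $E=O(\kappa)$ and $E=0$ on $\p O$. Thus \eqref{cone} holds
for small $\kappa$.

Apply Lemma \ref{L3} in $(a_0,a_1)\times\Omega$. We obtain a
supersonic shock-free flow in $O$ that satisfies the slip condition.
It equals $u^-x_1$ for $x_1\le a_0$ and $u^-x_1-C_\kappa$ for
$x_1\ge a_1$, where $C_\kappa=\int(u^--v)$. Extend it continuously to
$x_1>t$ with gradient $u^+e_1$. The result is a transonic shock
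solution with $c_1=u^+$. As $C_\kappa$ is strictly increasing in
$\kappa$, these solutions are distinct.

\medskip
{\it Step 2. The flow on both sides of the front in} (ii). For small
$s$, define $c_1(s)$ near $u^+$ by
$$
\frac{\rho(c_1)}\pi\int_0^\pi\big(c_1^2-s^2\sin^2x_2\big)^{1/2}dx_2=m_*.
$$
The derivative of $q\rho(q)$ is positive at $u^+$. Hence $c_1(s)$ is
continuous, $c_1(0)=u^+$, and $c_1(s)>u^+$ for $s\ne0$. Let
$\vp_s^+(x_1,x_2)$ be the analytic solution of \eqref{pf} with
$$
\vp_s^+=s\cos x_2,\qquad
\p_1\vp_s^+=\big(c_1(s)^2-s^2\sin^2x_2\big)^{1/2}\qquad\text{on }x_1=1.
$$
As $s\to0$, these data tend to those of the uniform flow in every
complex strip $|\mathrm{Im}\,x_2|<R$. Equation \eqref{pf} is
invariant under dilations. So the Cauchy--Kovalevskaya theorem gives
the solution, for small $s$, in
$|x_1-1|+|\mathrm{Im}\,x_2|<\varsigma R$, with $\varsigma>0$
independent of $R$. Its gradient tends there to $u^+e_1$. We take $R$
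large.

On $x_1=t$, let $v_s(x_2)$ be the solution near $u^-$ of
$$
j_1(v_s,\p_2\vp_s^+,0)=j_1(\nabla\vp_s^+).
$$
In the same way, the data $\vp_s^-=\vp_s^+$, $\p_1\vp_s^-=v_s$ on
$x_1=t$ determine a supersonic solution for $-1\le x_1\le t$. Both
solutions are even and $2\pi$-periodic in $x_2$, and both have mean
flux $m_*$. They satisfy the jump condition and the entropy condition
on $x_1=t$. We can therefore write
$$
\vp_s^-=u^-x_1+\mathrm{const}+\phi_s,\qquad
j(\nabla\vp_s^-)=m_*e_1+\nabla^\perp\Psi_s,
$$
where $\nabla^\perp=(\p_2,-\p_1,0)$, the function $\Psi_s$ is odd and
periodic in $x_2$, and $\phi_s,\Psi_s\to0$ in $C^2$.

\medskip
{\it Step 3. Connection with the uniform inflow.} Let $\chi(x_1)$
increase smoothly from $0$ to $1$ within a compact subinterval $I_0$
of $(a_0,a_1)$. In $O=(a_0,a_1)\times\R^2$, put
$$
\bar\vp=V+\chi\phi_s,\qquad\bar m=m_*e_1+\nabla^\perp(\chi\Psi_s).
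$$
To the left of $I_0$, the defect is $-he_1$. To the right of $I_0$,
it is
$$
j(u^-e_1+\nabla\phi_s)-j(ve_1+\nabla\phi_s)=-h\,(e_1+o(1))
\qquad\text{as }s\to0.
$$
On $I_0$, it is $-he_1+o(1)$, and $h$ is bounded below there. Thus
\eqref{cone} holds if $\kappa$ is fixed small and $s$ is then small
enough. Lemma \ref{L3} gives a $\cG$-invariant supersonic shock-free
flow that joins $u^-x_1$ to $\vp_s^-$, up to an additive constant.
Continue it by $\vp_s^+$, with the same constant, for $x_1>t$. This
is a transonic shock solution with $c_1=c_1(s)$, and (ii) follows.

\section{Proof of Theorem \ref{T3}}

We divide the proof into two steps.

\medskip
{\it Step 1. A plane flow with a defect.} Near the origin,
\eqref{pf} is a strictly hyperbolic equation in two variables, and
the wall is not characteristic. Solving the Cauchy problem on the
wall, we extend $\phi$ to a smooth solution in a full neighborhood of
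the origin. Let $\Psi$ be its stream function, so that
$\nabla^\perp\Psi=j(\nabla\phi)$ and $\Psi=0$ on the wall. Put
$\beta=\beta(|\nabla\phi(0)|)$ and
$$
Q=[-a,a]\times[-h,h],\qquad h=\frac a{20\beta}.
$$
We take $a$ so small that $Q\subset B$, that $|w|\le h/16$ on
$[-a,a]$, and that the characteristics in $Q$ satisfy
$|dx_1/dx_2|<2\beta$. Let $\zeta\ge0$ be smooth and positive exactly
in the interior of $\frac12Q$. Consider the system
\begin{equation}\label{side}
\nabla^\perp\Psi_s=(1-s\zeta\Psi_s)\,j(\nabla\phi_s)\quad\text{in }Q,
\qquad(\phi_s,\Psi_s)=(\phi,\Psi)\quad\text{near }x_2=h.
\end{equation}
It can be solved for the $x_2$-derivatives. It is then strictly
hyperbolic with $x_2$ as the evolution variable, since its
linearization at the origin, for $s=0$, is
$$
\rho\,\p_2\dot\phi=-\p_1\dot\Psi,\qquad
\p_2\dot\Psi=-\rho\beta^2\p_1\dot\phi.
$$
For $s=0$ it has the solution $(\phi,\Psi)$. By continuous dependence
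and finite speed of propagation, for small $s>0$ it has a smooth
solution in $Q$ that tends to $(\phi,\Psi)$ in $C^\infty$ and equals
$(\phi,\Psi)$ for $|x_1|\ge\frac34a$ and for $x_2\ge h/2$.

Let $x_2=w_s(x_1)$ be the curve $\{\Psi_s=0\}$. We may assume that
$|w_s|\le h/8$. Above this curve, $m_s=\nabla^\perp\Psi_s$ is
divergence-free, and its defect is $-s\zeta\Psi_sj(\nabla\phi_s)$.
This defect is antiparallel to the velocity. It vanishes on the new
wall and near $\p Q$. Fix $s$ so small that its size is at most
$\ve_0/2$, where $\ve_0$ is given by Lemma \ref{L3} for a fixed
interval around the speeds in $Q$.

\medskip
{\it Step 2. Perturbation of the wing.} Let $I=[-a/4,a/4]$. Let
$\chi\in C_c^\infty((-h/8,h/8))$ equal $1$ near $0$, and flatten the
perturbed wall by the map
$$
X_b(y)=\big(y_1,\ y_2+w_s(y_1)+\chi(y_2)b(y_1,y_3),\ y_3\big).
$$
We pull back potentials as functions, and fluxes by the Piola
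transform, which preserves the divergence-free condition. The mass
flux of a potential $\vp$ then becomes a smooth function
$j_b(y,\nabla_y\vp)$, which depends on $b$ through $b$ and
$\nabla b$.

Let $(\hat\vp,\hat m)$ be the pull-back of $(\phi_s,m_s)$ by $X_0$.
Put $\xi(y_2)=y_2\chi(y_2)$ and
$$
\bar\vp=\hat\vp+\xi(y_2)\,G(y_1,y_3).
$$
The slip condition for $\bar\vp$ on the perturbed wall is a linear
algebraic equation that determines $G$. On $y_2=0$, the difference
$T=j_b(y,\nabla\bar\vp)-\hat m$ is then a tangential field
$(T_1,0,T_3)$. Both $G$ and $T$ are supported in $I\times\R$, and
their $C^2$ norms are $O(\|b\|_{C^3})$. Put
$$
\bar m=\hat m+\xi'(y_2)\,T-\xi(y_2)(\p_1T_1+\p_3T_3)\,e_2.
$$
Then $\dv\bar m=0$, and $\bar m=j_b(y,\nabla\bar\vp)$ on $y_2=0$.

The new defect differs from the old one only where $y_1\in I$ and
$0\le y_2\le h/8$. The difference is $O(\|b\|_{C^3})$ in $C^1$ and
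vanishes on $y_2=0$, so it is $O(\|b\|_{C^3}\,y_2)$. On the same set,
the size of the old defect is at least a positive constant times
$y_2$. Hence, in the original coordinates, \eqref{cone} holds when
$\|b\|_{C^3}$ is small enough.

Apply Lemma \ref{L3} in the part of $\mathrm{int}\,Q\times\R$ above
the wing. The resulting flow is even and $2\pi$-periodic in $x_3$,
has the gradient of $\bar\vp$ on the wing, and equals $\phi$ near
$\p Q\times\R$. Extending it by $\phi$ completes the proof.

\section{Proof of Theorem \ref{T4}}

The errors in Lemma \ref{L2} can no longer be absorbed pointwise into
$\mu$, since the range of $A(u)$ does not contain all of them. We
remove them by solving a linear system instead.

Put $U=qe_1$ and $\sigma_0=10^{-6}$. We use the Banach algebra
$$
X=L^\infty\big(\R_{x_1};C^{\sigma_0}(\R^2/2\pi\Z^2)\big)
$$
and the seminorm $[f]=\sup_{h\ne0}|h|^{-1}\|f(\cdot+h)-f\|_X$, which
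controls the Lipschitz constant. For $z=(u,\mu)$, let
$$
\cF(z)=J(u)+A(u)\mu,\qquad\cL=D\cF(U,0).
$$

\medskip
{\it Step 1. The linear problem.}

\begin{lemma}\label{L4}
There is a bounded linear operator $G$ from $4\times3$ matrix fields
in $X$ to pairs $GH=(v,\mu)\in X$ such that
$$
\curl v=0,\qquad\dv\cL(GH)=\dv H.
$$
It commutes with translations and with $\cG$. It is causal: if $H=0$
for $x_1<a$, then $GH=0$ for $x_1<a$.

Moreover, there is a smooth $\cG$-invariant pair $w_*=(v_*,\mu_*)$,
supported in $1\le x_1\le2$, with $v_*\not\equiv0$, $\curl v_*=0$ and
$\dv\cL w_*=0$.
\end{lemma}

\begin{proof}
Evaluate $\rho,M,\beta$ at $U$, and let $\tau=x_1/\beta$. The circle
$\cC(U)$ consists of the vectors $\omega=(1,\beta n)/M$ with
$n\in\mathbb S^1$. Let $e$, $\mathbf m$ and $\Sigma$ be the means of
$\mu$, $\mu n$ and $\mu\,n\otimes n$ over it. Any such triple with
$\Sigma$ symmetric and $\tr\Sigma=e$ is realized by
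$$
\mu=e+2\mathbf m\cdot n+4(\Sigma-\tfrac e2I):n\otimes n.
$$
Subtract $U$ times the mass equation from the momentum equations. For
$v=\nabla\psi$, the remaining linear term
$\rho(v\otimes U-(U\cdot v)I)$ is divergence-free. By \eqref{R},
$$
R^0=-\frac\rho q\Big(1+\frac{\gamma-1}2M^2,\ \beta n\Big),\qquad
R^S-U\otimes R^0=\frac{\rho\beta}{M^2}\,(1,\beta n)\otimes(-\beta,n).
$$
After elementary row operations, the equation
$\dv\cL(\nabla\psi,\mu)=\dv H$ thus becomes
\begin{equation}\label{lin}
\p_\tau e-\nabla'\cdot\mathbf m=f_1,\qquad
\p_\tau\mathbf m-\nabla'\cdot\Sigma=f',\qquad
(\p_\tau^2-\Delta')\psi+\kappa\,\p_\tau e=f_0.
\end{equation}
Here $\kappa=(\gamma+1)M^2/(2q\beta)\ne0$, and $f_0,f_1,f'$ are
divergences of fixed linear combinations of the rows of $H$.

The means of the right-hand sides over the cross-section have the
form $\p_\tau F_0,\p_\tau F_1,\p_\tau F'$. For these we take $e=F_1$,
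$\mathbf m=F'$, $\Sigma=\frac e2I$ and $\p_\tau\psi=F_0-\kappa e$.

On functions with zero cross-sectional mean, let
$$
\mathsf D=(-\Delta')^{1/2},\qquad\mathsf R=\nabla'\mathsf D^{-1},\qquad
\mathsf Tf(\tau)=\int_0^\infty e^{-s\mathsf D}f(\tau-s)\,ds,\qquad
\mathsf P=\mathsf D\mathsf T.
$$
Then $\mathsf T$ inverts $\p_\tau+\mathsf D$, and
$\p_\tau\mathsf T=1-\mathsf P$, $\nabla'\mathsf T=\mathsf R\mathsf P$,
$\mathsf R\cdot\mathsf R=-1$. The Riesz transforms $\mathsf R$ are
bounded on $C^{\sigma_0}$. The operator $\mathsf P$ is bounded on
$X$, because $\mathsf De^{-s\mathsf D}$ has norm at most
$C2^ke^{-c2^ks}$ on the $k$th Littlewood--Paley block in $L^\infty$.
All these operators commute and are causal.

The functions $g_0=\mathsf Tf_0$, $g_1=\mathsf Tf_1$ and
$g'=\mathsf Tf'$ lie in $X$. Put $\psi=\mathsf T\Psi$ and
$Q(z)=(1-z)^2+z^2$. Then \eqref{lin} follows from
\begin{gather*}
(1-\mathsf P)e-\mathsf P\,\mathsf R\cdot\mathbf m=g_1,\qquad
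(1-\mathsf P)\mathbf m-\mathsf P\,\Sigma\mathsf R=g',\\
Q(\mathsf P)\Psi+\kappa(1-\mathsf P)e=g_0.
\end{gather*}
Take $\mathbf m=g'-\mathsf P\mathsf Ra$, with a scalar unknown $a$.
The second equation holds if $\Sigma\mathsf R=\mathbf b$, where
$\mathbf b=-g'-(1-\mathsf P)\mathsf Ra$. A symmetric solution with
trace $e$ is
$$
\Sigma=\Sigma_0+(I+\mathsf R\otimes\mathsf R)(e-\tr\Sigma_0),\qquad
\Sigma_0=-\mathsf R\otimes\mathbf b-\mathbf b\otimes\mathsf R
-\mathsf R\otimes\mathsf R\,(\mathsf R\cdot\mathbf b).
$$
With $g_2=g_1+\mathsf P\,\mathsf R\cdot g'$, the other two equations
read
$$
(1-\mathsf P)e-\mathsf P^2a=g_2,\qquad
\kappa(1-\mathsf P)e+Q(\mathsf P)\Psi=g_0.
$$
The polynomials $1-z$, $z^2$ and $Q(z)$ are pairwise coprime. So
there are polynomials $E_0,E_2$ such that, modulo $z^2$ and modulo
$Q$ respectively, $(1-z)E_2$ is congruent to $1$ and $0$, and
$\kappa(1-z)E_0$ is congruent to $0$ and $1$. Take
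$e=E_0(\mathsf P)g_0+E_2(\mathsf P)g_2$. Polynomial division then
gives $a$ and $\Psi$ as polynomials in $\mathsf P$ applied to $g_0$
and $g_2$. This defines $G$.

Finally, let $b(\tau)\not\equiv0$ be smooth and supported in
$1\le x_1\le2$, and put $B=b''+b$. The functions
\begin{gather*}
\psi=-\kappa b'\cos x_2,\qquad e=B\cos x_2,\qquad
\mathbf m=(B'\sin x_2,0),\\
\Sigma=\mathrm{diag}(-B'',\,B+B'')\cos x_2
\end{gather*}
solve the homogeneous system \eqref{lin}. They define $w_*$.
\end{proof}

{\it Step 2. The nonlinear correction.} The map $\cF$ is smooth near
$(U,0)$ in $X$. If $z-(U,0)$ and $E$ lie in a fixed small ball of
$X$, the contraction principle gives a unique small solution of
$$
w=G\big(E-\cF(z+w)+\cF(z)+\cL w\big).
$$
It is a Lipschitz function of $(z,E)$ and commutes with translations.
Therefore
\begin{equation}\label{cor}
\dv\cF(z+w)=\dv(\cF(z)+E),\qquad\|w\|_X\le C\|E\|_X,\qquad
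[w]\le C([z]+[E]).
\end{equation}
The velocity component of $w$ is curl-free. The Picard iteration
shows that $w$ is $\cG$-invariant if $(z,E)$ is, and that $w$ in
$x_1<a$ depends only on $(z,E)$ in $x_1<a$.

\medskip
{\it Step 3. The iteration.} Take the parameters \eqref{par} with
$\Lambda_0=1$ and $\delta_0$ small. For each $s\in\{0,1\}$, we
construct $\cG$-invariant pairs $z_n=(u_n,\mu_n)$ such that
\begin{equation}\label{ind2}
\begin{gathered}
\curl u_n=0,\qquad\dv\cF(z_n)=0,\qquad[z_n]\le\Lambda_n,\\
\|\mu_n-\delta_n^2\|_X\le\tfrac12\delta_n^2,\qquad
\|u_n-U\|_X\le\delta_0+\sum_{i<n}\delta_i^{0.8}.
\end{gathered}
\end{equation}
To start, apply Step 2 to
$$
z=(U,\delta_0^2)+s\delta_0^{2.02}w_*,\qquad
E=\cF(U,\delta_0^2)+s\delta_0^{2.02}\cL w_*-\cF(z),
$$
and put $z_0=z+w$. As $\|E\|_X+[E]\le C\delta_0^4$, \eqref{ind2}
holds for $n=0$.

Given $z_n$, apply Lemma \ref{L2} in $O=\R^3$ to $u_n$ and
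$\mu=\mu_n-\delta_{n+1}^2$, with $\delta=\delta_n$ and
$\Lambda=\Lambda_n\delta_n^{-3}$. Call the result $\psi_n,W_n$, and
put
$$
z=(u_n+\nabla\psi_n,\delta_{n+1}^2),\qquad
E_n=\cF(z_n)+\curl W_n-\cF(z).
$$
By \eqref{e2}, $|E_n|\le2\delta_n^{2.05}$. By \eqref{e1} and
$\Lambda_{n+1}^{\sigma_0}\le\delta_n^{-0.001}$,
$$
\|\nabla\psi_n\|_X\le C\delta_n^{0.89},\qquad
[z]+[E_n]\le C\delta_n^{0.8}\Lambda_{n+1}.
$$
Interpolation gives $\|E_n\|_X\le C\delta_n^{2.049}$. Let $w_n$ be
the correction of Step 2 for $(z,E_n)$, and put $z_{n+1}=z+w_n$. By
\eqref{cor},
$$
\|w_n\|_X\le\delta_n^{2.04}\le\tfrac12\delta_{n+1}^2,\qquad
[z_{n+1}]\le\Lambda_{n+1}.
$$
So \eqref{ind2} holds for $n+1$.

As in Lemma \ref{L3}, the $C^\alpha$ norms of $\nabla\psi_n$ and
$w_n$ are summable. Hence $u_n$ converges in $C^\alpha$ to a
$\cG$-invariant curl-free field $u^s$, while $\mu_n\to0$. Thus
$\dv J(u^s)=0$, and the potential of $u^s$ belongs to $\mathcal S$ if
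$\delta_0$ is small. Summing the increments, we find
\begin{equation}\label{sum}
\begin{aligned}
u^s&=U+s\delta_0^{2.02}v_*+\nabla\psi^s+O(\delta_0^{2.04}),\\
J(u^0)&=\cF(U,\delta_0^2)+\curl W+O(\delta_0^{2.04}),
\end{aligned}
\end{equation}
where $\psi^s=\sum\psi_n$ and $W=\sum W_n$ are bounded by
$C\delta_0^9$.

\medskip
{\it Step 4. Conclusion.} The two initial pairs agree for $x_1<1$. By
locality in Lemma \ref{L2} and causality in Step 2, the $n$th step
shortens the region of agreement by at most $2\delta_n^4$. Hence
$u^0=u^1$ for $x_1\le0$, and we may normalize the potentials to agree
there. Multiply the first line of \eqref{sum} by $v_*$ and integrate
over one cross-sectional period. This gives
$$
\int(u^1-u^0)\cdot v_*=\delta_0^{2.02}\int|v_*|^2+O(\delta_0^{2.04})\ne0,
$$
which proves (i).

For each positive integer $k$, the field $u^0(kx)$ is again the
velocity of a flow in $\mathcal S$. Pass to a subsequence along which
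the velocities and mass fluxes converge weakly-$*$ to $\bar u$ and
$\bar m$. Since $\psi^0$ and $W$ are bounded, their rescaled
derivatives converge weakly to zero. By \eqref{sum} and \eqref{A0},
$$
\bar u=U+O(\delta_0^{2.04}),\qquad
\bar m=(1-\Gamma\delta_0^2)\,j(U)+O(\delta_0^{2.04}).
$$
For small $\delta_0$, it follows that $\bar m\ne j(\bar u)$ almost
everywhere. This completes the proof of Theorem \ref{T4}.

\end{document}
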